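# An Oracle-Polynomial Version of John's Ellipsoid Theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K\subset\mathbb R^n$ be a convex body given by a separation oracle. We give a deterministic algorithm that finds a point $a$ and an origin-centered ellipsoid $E$ with
$$
a+E\subset K\subset a+(n+\varepsilon)E,
$$
in time polynomial in the input length and $\log(1/\varepsilon)$. Simplices show that the factor $n$ is optimal in every dimension. This closes the gap between John's theorem and the algorithmic factor $(n+1)\sqrt n$ of Grötschel, Lovász, and Schrijver.

The proof starts from the quadratic inequality behind the intermediate ellipsoids used to settle Khachiyan's conjecture. Its rank-one solutions record the radius of the body, but an oracle algorithm cannot optimize over them. A polyhedral lift of the ball enlarges them to a tractable family of solutions. One convex program over this family gives a weighted trace constraint, and an intermediate ellipsoid turns that constraint into a better rounding. We also show that the two inclusions can be witnessed by polytopes of polynomial size.

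**Keywords:** John ellipsoid; rounding of convex bodies; separation oracle; trace constraint; extended formulation.

## 1. Main result and proof strategy

By John's theorem [5], every convex body in $\mathbb R^n$ lies between an ellipsoid and its concentric dilate by the factor $n$. We prove that a deterministic polynomial-time algorithm reaches this factor, up to an exponentially small error, using only a separation oracle for the body.

Let $B$ be the Euclidean unit ball. A *$\rho$-rounding* of a convex body $K\subset\mathbb R^n$ is a point $a$ together with a nonsingular matrix $F$ such that
$$
a+FB\subset K\subset a+\rho FB. \tag{1.1}
$$
We work in the model of [4]. The algorithm receives $n$ and rationals $0<r<R$, with the promise that $K\subset RB$ and that $K$ contains some ball of radius $r$. It may call a weak separation oracle for $K$, as defined in Appendix A.

**Theorem 1.1.** *There is a deterministic algorithm that, given such a body with $n\ge2$ and a rational $0<\varepsilon\le1$, computes a rational $(n+\varepsilon)$-rounding of $K$. The number of oracle calls and bit operations is polynomial in $n$ and the binary lengths of $r,R,\varepsilon$.*

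*Moreover, the factor $n$ cannot be lowered in any dimension, and the statement is false for $\varepsilon=0$.*

The theorem does not say that the output is close to the maximum-volume inscribed ellipsoid. No deterministic algorithm can guarantee that with polynomially many oracle calls [1]. John's factor must therefore be reached without computing John's ellipsoid.

The shallow-cut ellipsoid method gives the factor $(n+1)\sqrt n$ [13; 4, Theorem 4.6.1]. Kochol's approximation of the ball [11] lowers this to $O(n^{3/2}/\sqrt{\log n})$, and we know of no better deterministic bound. Factors close to $n$ were available for explicitly listed polytopes [9, 10]. For general bodies they were available by random sampling [6, 7], at a cost polynomial in $1/\varepsilon$. Theorem 1.1 thus improves both the deterministic factor and the dependence of the randomized method on the accuracy.

Our starting point is the proof of Khachiyan's conjecture by Zhou, Zou, and Liu [18]. Using a construction from [16, 8], they pair an inscribed ellipsoid with the unit ball to obtain an intermediate ellipsoid. Maximality bounds its trace, and two such bounds are then combined. We observe that the construction does not need an actual inscribed ellipsoid as input. It needs only a vector and a symmetric matrix that satisfy one quadratic inequality. We call such a pair *admissible*.

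Every point $z\in K$ gives an admissible pair of trace $\|z\|$. Optimizing over these special pairs is intractable, but we construct a tractable convex set that contains them, up to a small error, and still consists of admissible pairs. Optimality over this set bounds all points of $K$ at once. Admissibility of the optimizer supplies the next inscribed ellipsoid.

**Organization of the proof.** Section 2 derives one improvement step, assuming that we can optimize over the rank-one pairs. Section 3 removes that assumption and assembles the algorithm, and Section 4 shows that the factor is sharp. Section 5 gives consequences. The geometric lemmas are stated where they are needed and proved in Section 6. Section 7 discusses earlier work, and Appendix A treats oracles and finite precision.

## 2. Two radius bounds from a rank-one model

### 2.1 Affine normalization and admissible pairs

Given a $\rho$-rounding $(a,F)$, replace $K$ by $F^{-1}(K-a)$. Then
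$$
B\subset K\subset\rho B, \tag{2.1}
$$
and we assume $\rho>n\ge2$. Write $h_K$ for the support function of $K$ and $\gamma_K$ for its gauge. For matrices, $\|\cdot\|$ is the operator norm, $\|\cdot\|_F$ is the Frobenius norm, and $\operatorname{sym}M=(M+M^\top)/2$.

Suppose that $b+SB\subset K$ with $S\succ0$. Then $\|Sv\|\le h_K(v)-v^\top b$, while $\|v\|\le h_K(v)$. By Cauchy–Schwarz,
$$
v^\top Sv\le h_K(v)\bigl(h_K(v)-v^\top b\bigr)\qquad\text{for all }v\in\mathbb R^n. \tag{2.2}
$$
We take this inequality as a definition. A pair $(b,S)$ with $S$ symmetric is **admissible** if it satisfies (2.2). The matrix may be indefinite, and $b$ may lie outside $K$. Since (2.2) is affine in $(b,S)$, the admissible pairs form a convex set. This set contains $(0,I)$.

### 2.2 Intermediate ellipsoids and the trace constraint

The next two statements are Lemmas 2.3 and 2.2 of [18], with containment of an ellipsoid weakened to admissibility.

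**Lemma 2.1 (Intermediate ellipsoid).** *Let $B\subset K$. If $(b,S)$ is admissible and $S\succ0$, then*
$$
\frac b2+\Bigl(S+\frac14bb^\top\Bigr)^{1/2}B\subset K.
$$

**Lemma 2.2 (Trace constraint).** *If $B$ has maximum volume among the ellipsoids in $K$, then every admissible pair satisfies $\operatorname{tr}S\le n$.*

Both are proved in Section 6.1.

### 2.3 The rank-one model

Let $z\in K$ and $u\in B$. Both $z$ and $-u$ lie in $K$, so
$$
\bigl(h_K(v)-v^\top z\bigr)\bigl(h_K(v)+v^\top u\bigr)\ge0 .
$$
Expanding this product shows that
$$
T(z,u)=\bigl(z-u,\ \operatorname{sym}(zu^\top)\bigr) \tag{2.3}
$$
is admissible. Its matrix has trace $u^\top z$. When $B$ is maximal, Lemma 2.2 gives $\|z\|\le n$ for all $z\in K$, which is John's theorem.

We cannot assume that $B$ is maximal, so we obtain a trace constraint from a different optimization. Let $\mathcal A$ be any compact convex set of admissible pairs that contains all the pairs $T(z,u)$. Put
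$$
\kappa=\frac1{\rho-1},\qquad
f(b,S)=\frac12\|S-2I\|_F^2+\frac\kappa2\|b\|^2. \tag{2.4}
$$
For a pair written as $(b,I+H)$, set
$$
\Gamma=\|H\|_F^2+\kappa\|b\|^2. \tag{2.5}
$$
The derivative of $f$ at $(b,I+H)$ along the segment toward $(b',S')$ is
$$
n-\Gamma-\operatorname{tr}\bigl((I-H)S'\bigr)+\kappa b^\top b'. \tag{2.6}
$$
At a minimizer of $f$ over $\mathcal A$, this is nonnegative for every $(b',S')\in\mathcal A$. That is a weighted form of the trace constraint. It reduces to $\operatorname{tr}S'\le n$ when $b=0$ and $H=0$.

Substituting $T(z,u)$ into (2.6), we now have two bounds valid for all $z\in K$ and $u\in B$:
$$
u^\top z\le\rho,\qquad
u^\top(I-H)z-\kappa b^\top(z-u)\le n-\Gamma. \tag{2.7}
$$

### 2.4 From two bounds to a better rounding

Neither bound in (2.7) improves the rounding by itself. The first is already known. The second has the desired right side, but it need not describe a dilate of an inscribed ellipsoid.

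We average them with weights $1-\sigma$ and $\sigma$, for a small $\sigma$. On the inner side, we apply Lemma 2.1 to the admissible pair $(2\sigma b,I+2\sigma H)$. The resulting outer and inner shapes agree to first order in $\sigma$, and the choice of $\kappa$ makes their centers agree as well. The term $\Gamma$ pays for the second-order errors. The following lemma makes this precise and allows an error in the second bound.

**Lemma 2.3 (Joint radius bound).** *Assume (2.1). Let $(b,I+H)$ be admissible, define $\Gamma$ by (2.5), and suppose that*
$$
u^\top(I-H)z-\kappa b^\top(z-u)\le\frac{n+\rho}2-\Gamma
\qquad(z\in K,\ u\in B). \tag{2.8}
$$
*Put*
$$
\sigma=\frac1{12\rho},\qquad
G=\frac{(I-\sigma H)^{-1}}{1+3\sigma^2\Gamma}.
$$
*Then $(\sigma b,G)$ is a $\rho'$-rounding of $K$, where*
$$
\rho'-n=\Bigl(1-\frac1{48\rho}\Bigr)(\rho-n). \tag{2.9}
$$

The proof is in Section 6.2. Repeating this step drives $\rho$ to $n$ geometrically. It remains to compute an admissible pair that satisfies (2.8).

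## 3. Extension to a computable family of pairs

The convex hull of the pairs (2.3) is not a usable choice of $\mathcal A$. Maximizing the trace over it computes $\max_{z\in K}\|z\|$, which an oracle-polynomial algorithm cannot approximate within a constant factor [3]. However, Section 2 allows any larger convex set, provided that all its members are admissible.

### 3.1 A polyhedral lift of the ball

We use a rational version of the approximation theorem of Ben-Tal and Nemirovski [2].

**Lemma 3.1 (Lifted ball).** *For rational $0<\delta<1$, one can compute rational vectors $\alpha_1,\dots,\alpha_J\in\mathbb R^N$ and a rational $n\times N$ matrix $L$ with $\|L\|\le1$ such that the polyhedron*
$$
\Pi=\{y\in\mathbb R^N:\alpha_j^\top y\le1\text{ for }j=1,\dots,J\}
$$
*satisfies*
$$
\Pi\subset[-3,3]^N,\qquad(1-\delta)B\subset L\Pi\subset B. \tag{3.1}
$$
*Here $N,J=O(n\log(2n/\delta))$, and the time is polynomial in $n$ and the binary length of $\delta$.*

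An explicit construction is given in Section 6.3.

### 3.2 A relaxation that preserves admissibility

Let $\Omega$ be the set of triples $X=(p,w,W)\in\mathbb R^n\times\mathbb R^N\times\mathbb R^{n\times N}$ with
$$
\gamma_K(p-W\alpha_j)+\alpha_j^\top w\le1,\qquad j=1,\dots,J. \tag{3.2}
$$
To each triple associate the pair
$$
b=p-Lw,\qquad S=\operatorname{sym}(WL^\top). \tag{3.3}
$$
Let $\mathcal A$ be the image of $\Omega$ under this linear map. The intended triples are $(z,y,zy^\top)$ with $z\in K$ and $y\in\Pi$, but $\Omega$ may contain many others.

**Proposition 3.2.** *Assume (2.1).*

1. *Every pair in $\mathcal A$ is admissible.*
2. *$\mathcal A$ contains $T(z,u)$ whenever $z\in K$ and $\|u\|\le1-\delta$.*
3. *$\Omega$ is a convex body. It contains the origin-centered Euclidean ball of radius $(1+2\max_j\|\alpha_j\|)^{-1}$, and every coordinate of every $X\in\Omega$ has absolute value at most $9\rho$.*

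*Proof.* Fix $X\in\Omega$ and $v\in\mathbb R^n$, and put $h=h_K(v)$. Since $v^\top x\le h\gamma_K(x)$ for all $x$, condition (3.2) gives $v^\top(p-W\alpha_j)\le h(1-\alpha_j^\top w)$. Equivalently,
$$
\alpha_j^\top(hw-W^\top v)\le h-v^\top p\qquad\text{for all }j.
$$
Because $\Pi$ is bounded, $y\mapsto\max_j\alpha_j^\top y$ is its gauge. Hence
$$
h-v^\top p\ge0,\qquad hw-W^\top v\in(h-v^\top p)\,\Pi. \tag{3.4}
$$
Applying $L$ and using (3.1), we get $\|hLw-LW^\top v\|\le h-v^\top p$. Now take the inner product with $-v$ and use $\|v\|\le h$:
$$
v^\top Sv-h\,v^\top Lw\le\|v\|(h-v^\top p)\le h(h-v^\top p).
$$
This is (2.2) for the pair (3.3), proving part 1.

For part 2, choose $y\in\Pi$ with $Ly=u$ and take $X=(z,y,zy^\top)$. Then $p-W\alpha_j=(1-\alpha_j^\top y)z$, so (3.2) holds. The image of $X$ is $T(z,u)$.

For part 3, the left side of (3.2) is convex and continuous in $X$. Since $\gamma_K\le\|\cdot\|$, it is at most $1+2\|\alpha_j\|$ times the Euclidean norm of $X$. This gives the inner ball. The first assertion of (3.4) shows that $p\in K$, and (3.2) shows that $w\in\Pi$. Finally, (3.4) with $v=e_i$ bounds the entries of the $i$th row of $W$ by $3h+3(h-p_i)\le9\rho$. ∎

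The gauge of $\Omega$ is the maximum of the $J$ left sides of (3.2). It can therefore be approximated using $J$ approximate evaluations of $\gamma_K$, and this makes $\Omega$ tractable.

**Proposition 3.3 (Computing the pair).** *Given a rational $\rho$-rounding with rational $\rho>n$, one can compute, in its normalized coordinates, a rational admissible pair satisfying (2.8). The time is oracle-polynomial in $n$ and the binary lengths of $r,R,\rho$ and the rounding.*

*Proof.* Put
$$
\eta=\frac{\rho-n}4,\qquad\delta=\frac\eta{2\rho^2},\qquad D=400\rho^2nN,
$$
where $N$ is the dimension in Lemma 3.1 for this $\delta$. Every pair in $\mathcal A$ has $\|S\|_F\le9\rho\sqrt{nN}$ and $\|b\|\le\rho+1$. Thus any two of them satisfy
$$
\|S-S'\|_F^2+\kappa\|b-b'\|^2\le D.
$$
By Proposition 3.2 and Lemma A.1, we can compute a rational $X\in\Omega$ whose pair $(b,I+H)$ minimizes $f$ over $\mathcal A$ up to an additive error $\eta^2/(2D)$. This pair is admissible.

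Let $(b',S')\in\mathcal A$, and let $\Lambda$ be the derivative (2.6). Moving a fraction $s=\eta/D\le1$ of the way toward $(b',S')$ changes $f$ by at most $s\Lambda+s^2D/2$. The change is at least $-\eta^2/(2D)$, so $\Lambda\ge-\eta$. That is,
$$
\operatorname{tr}\bigl((I-H)S'\bigr)-\kappa b^\top b'\le n+\eta-\Gamma. \tag{3.5}
$$
Taking $(b',S')=(0,0)$ gives $\Gamma\le n+\eta\le\rho$. Since $\kappa\le2/\rho$, it follows that $\|H\|\le\sqrt\rho$ and $\kappa\|b\|\le\sqrt2$.

For $z\in K$ and $u\in B$, apply (3.5) to $T(z,(1-\delta)u)$. Replacing $(1-\delta)u$ by $u$ increases the left side by at most
$$
\delta\bigl(\|I-H\|\rho+\kappa\|b\|\bigr)
\le\delta\bigl((1+\sqrt\rho)\rho+\sqrt2\bigr)\le2\delta\rho^2=\eta.
$$
As $n+2\eta=(n+\rho)/2$, this proves (2.8). ∎

### 3.3 Completion of the algorithm

Define
$$
\rho_0=\lceil4n^{3/2}\rceil,\qquad
\beta=\frac1{96\rho_0},\qquad
\rho_k=n+(1-\beta)^k(\rho_0-n),\qquad
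\omega=\frac{\beta\varepsilon}{4\rho_0}.
$$
The shallow-cut theorem gives a $2n^{3/2}$-rounding whose matrix is the square root of a rational matrix. Approximating it by Lemma A.2, with the parameter $1/4$, yields a rational $\rho_0$-rounding.

Given a rational $\rho_k$-rounding $(a,F)$ with $\rho_k>n+\varepsilon$, perform three steps.

1. Compute $(b,I+H)$ by Proposition 3.3, with $\rho=\rho_k$.
2. Replace $(a,F)$ by $(a+\sigma Fb,\ FG)$, with $\sigma$ and $G$ as in Lemma 2.3.
3. Round the result to a fixed dyadic grid by Lemma A.2, with the parameter $\omega$.

By (2.9), the factor after step 2 is at most $n+(1-2\beta)(\rho_k-n)$. Step 3 adds at most $4\omega\rho_0=\beta\varepsilon\le\beta(\rho_k-n)$. We therefore obtain a $\rho_{k+1}$-rounding.

After $O(n^{3/2}\log(n/\varepsilon))$ rounds, $\rho_k\le n+\varepsilon$. The grid is the same in every round, and its mesh has polynomial binary length. Every rounding has $\|a\|\le R$ and $\|F\|\le R$, and each $\rho_k$ has polynomial binary length. Hence all rounds receive inputs bounded by a single polynomial in the original input length. This proves the algorithmic part of Theorem 1.1.

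## 4. Sharpness via simplices

The lower bound is classical. We record it in a form that also locates the center.

**Lemma 4.1.** *Let $K$ be a simplex with barycentric coordinates $\lambda_0,\dots,\lambda_n$. Every $\rho$-rounding $(a,F)$ of $K$ satisfies $\lambda_j(a)\ge1/(\rho+1)$ for all $j$.*

*Proof.* Let $z_j$ be the vertex with $\lambda_j(z_j)=1$. By (1.1) and the symmetry of $FB$, the point $a-(z_j-a)/\rho$ lies in $K$. Thus $\lambda_j(a)-(1-\lambda_j(a))/\rho\ge0$. ∎

*Completion of the proof of Theorem 1.1.* Section 3 supplies the algorithm. Summing the inequalities of Lemma 4.1 gives $1\ge(n+1)/(\rho+1)$, so $\rho\ge n$ for every simplex. If $\rho=n$, all these inequalities are equalities and $a$ is the centroid. A simplex with an irrational centroid therefore has no rational $n$-rounding. ∎

## 5. Consequences of the construction

### 5.1 Other descriptions of the body

For well-bounded bodies, weak linear optimization gives weak separation in oracle-polynomial time. So does weak membership, if an inscribed ball is known [4, Chapter 4]. Theorem 1.1 holds in both models. In particular, it applies to full-dimensional $0/1$ polytopes that admit polynomial-time linear optimization. The matching polytope of a graph is an example, although it can have exponentially many vertices and exponentially many facets.

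### 5.2 Polytopal witnesses

Determinism has a purely geometric consequence.

**Corollary 5.1.** *There is an absolute constant $C$ with the following property. For every convex body $K\subset\mathbb R^n$, $n\ge2$, and every $0<\varepsilon\le1$, there are an origin-centered ellipsoid $E$, a point $a$, and polytopes $Q,P$ such that*
$$
a+E\subset Q\subset K\subset P\subset a+(n+\varepsilon)E.
$$
*Both the number of vertices of $Q$ and the number of facets of $P$ are at most $(n+\log(1/\varepsilon))^C$.*

*Proof.* We may assume that $B\subset K\subset nB$ and that $\varepsilon$ is a power of $1/2$. Let $Q_0=\operatorname{conv}\{\pm e_1,\dots,\pm e_n\}$ and $P_0=[-n,n]^n$. Every body between $Q_0$ and $P_0$ satisfies the input promise with $r=1/n$ and $R=n^2$.

Choose a weak separation oracle for $K$ that accepts exactly the points of $K$ and otherwise returns an inequality valid on all of $K$. Rounding an exact separating normal gives such an oracle. Run the algorithm with it. Let $Q$ be the convex hull of $Q_0$ and the accepted points. Let $P$ be the intersection of $P_0$ with the returned halfspaces.

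Then $Q\subset K\subset P$, and every answer in the run is also a legal answer for $Q$ and for $P$. The output is therefore an $(n+\varepsilon)$-rounding of both. The size bounds follow from the bound on oracle calls. ∎

### 5.3 John's inequality for several random points

Admissible pairs also give a stronger form of John's inequality, in which each coordinate may be measured at a different random point.

**Corollary 5.2.** *Suppose that $B$ is the maximum-volume ellipsoid in $K$. Let $X_1,\dots,X_n$ be random vectors in $K$ with a common mean, and put $\xi_i=e_i^\top X_i$. Then*
$$
\sum_{i=1}^n\mathbb E\,\xi_i^2\le n^2 .
$$

*Proof.* Let $c$ be the common mean, and set
$$
q=\sum_i\mathbb E\,\xi_i^2,\qquad p=\sum_i\mathbb E[\xi_i^2X_i],\qquad M=\sum_i\mathbb E[\xi_iX_i]\,e_i^\top .
$$
For $v\ne0$ and $h=h_K(v)$, expand the inequality
$$
\sum_i\mathbb E\bigl[(h-v^\top X_i)(\|v\|\xi_i+nv_i)^2\bigr]\ge0
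$$
and divide by $\|v\|$. This gives
$$
2n\,v^\top Mv\le\|v\|\bigl[(qh-v^\top p)+n^2(h-v^\top c)\bigr]+2nh\,v^\top c .
$$
The bracket is nonnegative, so we may replace $\|v\|$ by $h$. Thus
$$
\Bigl(\frac{p+n(n-2)c}{q+n^2},\ \frac{2n\operatorname{sym}M}{q+n^2}\Bigr)
$$
is admissible. Since $\operatorname{tr}M=q$, Lemma 2.2 gives $2nq/(q+n^2)\le n$. Hence $q\le n^2$. ∎

Taking every $X_i$ equal to one fixed point recovers John's theorem.

## 6. Proofs of the supporting results

None of the following proofs uses the results of Sections 3.2, 3.3, 4, or 5.

### 6.1 Containment and first-order maximality

*Proof of Lemma 2.1.* We follow the computation in [18]. Fix $v\ne0$, and put $h=h_K(v)>0$ and $s=v^\top b$. Since $S\succ0$, admissibility implies $h>s$, and hence $h-s/2>0$. It also gives
$$
v^\top\bigl(S+\tfrac14bb^\top\bigr)v\le h(h-s)+\frac{s^2}4=\Bigl(h-\frac s2\Bigr)^2 .
$$
The ellipsoid in the lemma therefore has support function at most $s/2+(h-s/2)=h$ in the direction $v$. ∎

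*Proof of Lemma 2.2.* By convexity, $(tb,\ I+t(S-I))$ is admissible for $0\le t\le1$. Its matrix is positive definite for small $t$. Lemma 2.1 and maximality then give $\det(I+t(S-I))\le1$. Differentiating at $t=0$ yields $\operatorname{tr}(S-I)\le0$. ∎

### 6.2 The joint radius bound

*Proof of Lemma 2.3.* Put $g=(\rho-n)/2$, so that the right side of (2.8) is $\rho-g-\Gamma$. Taking $z=u=0$ shows that $\Gamma\le\rho$. Since $\rho\ge2$, we have $1/\rho\le\kappa\le2/\rho$. Definition (2.5) now gives
$$
\|H\|\le\sqrt\Gamma,\qquad
\|b\|\le\sqrt{\rho\Gamma},\qquad
\kappa\|b\|\le\sqrt{2\Gamma/\rho},\qquad
\|\sigma H\|\le\frac14 . \tag{6.1}
$$
In particular, $G$ is well defined and positive definite.

*Inner inclusion.* The pair
$$
(2\sigma b,\ I+2\sigma H)=(1-2\sigma)(0,I)+2\sigma(b,I+H)
$$
is admissible, and its matrix is positive definite. By Lemma 2.1,
$$
\sigma b+(I+2\sigma H+\sigma^2bb^\top)^{1/2}B\subset K.
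$$
It suffices to show that $G^2\preceq I+2\sigma H$. Each eigenvalue $x$ of $\sigma H$ satisfies $|x|\le1/4$ and $x^2\le\sigma^2\Gamma$. Therefore
$$
\begin{aligned}
(1+3\sigma^2\Gamma)^2(1-x)^2(1+2x)
&\ge(1+6x^2)(1-3x^2+2x^3)\\
&\ge(1+6x^2)\bigl(1-\tfrac72x^2\bigr)\\
&=1+\tfrac52x^2-21x^4\ \ge\ 1 .
\end{aligned}
$$
This is the required matrix inequality, so $\sigma b+GB\subset K$.

*Outer inclusion.* Fix $z\in K$ and write
$$
y=(I-\sigma H)(z-\sigma b)=tu,\qquad t\ge0,\quad\|u\|=1 .
$$
Expanding $t=u^\top y$ gives
$$
t=(1-\sigma)u^\top z+\sigma u^\top(I-H)z-\sigma b^\top u+\sigma^2u^\top Hb .
$$
Bound the first term by (2.1) and the second by (2.8). Since $\kappa+1=\kappa\rho$, the terms linear in $b$ combine to give
$$
t\le\rho-\sigma(g+\Gamma)+\sigma\kappa\,b^\top(z-\rho u)+\sigma^2u^\top Hb. \tag{6.2}
$$
The definition of $y$ also shows that
$$
z-\rho u=(t-\rho)u+\sigma Hz+\sigma(I-\sigma H)b .
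$$
Substitute this into (6.2) and set $\theta=\sigma\kappa\,b^\top u$. We obtain
$$
(1-\theta)(t-\rho)\le-\sigma(g+\Gamma)+\sigma^2\Theta, \tag{6.3}
$$
where
$$
\Theta=\kappa b^\top Hz+\kappa b^\top(I-\sigma H)b+u^\top Hb .
$$
By (6.1), (2.5), and $\|z\|\le\rho$,
$$
\Theta\le\bigl(\sqrt{2\rho}+\tfrac54+\sqrt\rho\bigr)\Gamma\le3\rho\Gamma .
$$
Hence $\sigma^2\Theta\le\sigma\Gamma/4$, and the right side of (6.3) is at most $-\sigma g-\frac34\sigma\Gamma$. Also $|\theta|\le\sqrt2\,\sigma<1$, so $0<1-\theta<2$. It follows that
$$
t\le\rho-\frac{\sigma g}2-\frac{3\sigma\Gamma}8 .
$$
In particular $t\le\rho$, and therefore
$$
\|G^{-1}(z-\sigma b)\|=(1+3\sigma^2\Gamma)\,t\le t+\frac{\sigma\Gamma}4\le\rho-\frac{\sigma g}2 .
$$
The last expression equals $\rho-(\rho-n)/(48\rho)=\rho'$. ∎

### 6.3 The lifted ball

*Proof of Lemma 3.1.* Let $m\ge1$ be the least integer with $4^{1-m}n\le\delta$. Put $N=n(m+1)$ and $d_k=2^{-k-1}$. Let $\Pi_0$ consist of the arrays $(y_{ik})$, with $1\le i\le n$ and $0\le k\le m$, that satisfy
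$$
\begin{gathered}
|y_{ik}|\le y_{i,k+1}+d_k\quad(k<m),\qquad |y_{im}|\le2^{1-m},\\
\sum_{i}\sum_{k<m}\bigl(2d_ky_{i,k+1}+d_k^2\bigr)\le1 .
\end{gathered} \tag{6.4}
$$
These are $2N+1$ linear inequalities. Backward induction on $k$ gives $|y_{ik}|\le2^{-k}+2^{-m}\le2$.

Squaring the first constraint gives
$$
y_{ik}^2-y_{i,k+1}^2\le2d_ky_{i,k+1}+d_k^2. \tag{6.5}
$$
Summing over $i$ and $k$ yields $\sum_iy_{i0}^2\le1+4^{1-m}n\le1+\delta$.

Conversely, given $u\in B$, set $y_{i0}=u_i$ and $y_{i,k+1}=|y_{ik}|-d_k$. Then $|y_{ik}|\le2^{-k}$, and equality holds in (6.5). The sum in (6.4) is therefore at most $\|u\|^2\le1$, so $y\in\Pi_0$.

To find an interior point, put $\zeta=2^{-m}/(4nm)$ and define
$$
y^0_{i0}=0,\qquad y^0_{i,k+1}=|y^0_{ik}|-d_k+\zeta .
$$
Induction gives $|y^0_{ik}|\le2^{-k}+k\zeta$, so all entries have absolute value at most $1$. The first two families in (6.4) hold strictly. Each summand in the last constraint equals
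$$
(|y^0_{ik}|+\zeta)^2-(y^0_{i,k+1})^2\le(y^0_{ik})^2-(y^0_{i,k+1})^2+3\zeta .
$$
Their sum is thus at most $3nm\zeta<1$.

Take $\Pi=\Pi_0-y^0$, and divide each inequality by its slack at $y^0$ to obtain the vectors $\alpha_j$. Then $\Pi\subset[-3,3]^N$. Finally, let $Ly=(1-\delta)(y_{10},\dots,y_{n0})$. Since $Ly^0=0$ and $(1-\delta)\sqrt{1+\delta}\le1$, both inclusions for $L\Pi$ in (3.1) follow. All the data have polynomial binary length. ∎

## 7. Related work and further directions

### 7.1 Rounding algorithms

Rounding became an algorithmic tool through Lenstra's work on integer programming [12]. The general oracle version is the weak Löwner–John ellipsoid of [13, 4]. There, a factor of about $n$ comes from the permitted depth of a shallow cut. A further factor $\sqrt n$ arises because only the endpoints of the axes are tested for membership. Kochol's test sets [11] reduce the second factor to $O(\sqrt{n/\log n})$. This is the best possible order for a polynomial test set whose convex hull must contain a ball.

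An explicit list of facets or vertices avoids the second loss, since the relevant containment can be checked directly. Khachiyan and Todd [10] treat the inscribed ellipsoid of a polytope given by inequalities, and Khachiyan [9] rounds a polytope given by points.

For general bodies, Kannan, Lovász, and Simonovits [6] proved that a multiple of the inertia ellipsoid is an $n$-rounding. Their sampling algorithm [7] approximates that ellipsoid with high probability. Theorem 1.1 uses neither sampling nor a list of facets or vertices.

### 7.2 Limits of the oracle model

Bárány and Füredi [1] showed that polynomially many deterministic queries leave the volume uncertain by a factor $(cn/\log n)^n$. This happens even when the oracle answers as a Euclidean ball would. Brieden et al. [3] determined the corresponding limits for radii.

So there are two separate obstacles to rounding. Simplices force the factor $n$, and limited information forces a factor of order $n/\log n$ on bodies that appear round. Theorem 1.1 shows that these two losses do not compound. It is consistent with the lower bounds because the largest trace in $\mathcal A$ may greatly exceed the true radius.

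### 7.3 Intermediate ellipsoids and lifted relaxations

The intermediate ellipsoid is due to Tarasov, Khachiyan, and Erlikh [16]; see also [8]. We take from Zhou, Zou, and Liu [18] its algebraic form, its pairing with a trace constraint, and the idea of averaging two bounds with weights that cancel first-order terms. Their estimate for fractional trace powers is not needed here.

Condition (3.2) multiplies the constraints of $\Pi$ by those of $K$ and linearizes the products. This device comes from Sherali and Adams [15] and from Lovász and Schrijver [14]. The latter also showed that such relaxations are tractable with a separation oracle. Lemma 3.1 follows the folding idea of [2], applied to the square function as in Yarotsky's sawtooth construction [17].

The contributions of this paper are Proposition 3.2, which shows that the relaxation preserves admissibility, and Lemma 2.3, which converts optimality over it into geometric convergence to John's factor.

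### 7.4 Further directions

The polynomial in Theorem 1.1 has large degree, and we have not optimized it. It would be useful to approach the running time of the shallow-cut method. For centrally symmetric bodies, the best deterministic factor lies between the orders $n/\log n$ and $n/\sqrt{\log n}$ [1, 11], and our argument does not determine it. We also do not know whether Corollary 5.1 holds for $\varepsilon=0$ with polytopes of size polynomial in $n$.

**Proof provenance.** This paper was written by an AI language model. Its proofs have not been machine-checked.

## Appendix A. Oracle facts and finite precision

Write $K^{+\xi}=K+\xi B$ and $K^{-\xi}=\{x:x+\xi B\subset K\}$. Both oracles below receive a rational point $y$ and a rational $\xi>0$.

- A *weak separation oracle* either asserts that $y\in K^{+\xi}$, or returns a rational $c$ with $\|c\|_\infty=1$ and $c^\top x\le c^\top y+\xi$ for all $x\in K^{-\xi}$. Its answers have polynomial length.
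- A *weak membership oracle* asserts either that $y\in K^{+\xi}$ or that $y\notin K^{-\xi}$.

A returned vector $c$ implies $y\notin K^{-3\xi}$, so the first oracle provides the second.

The proof of Theorem 1.1 uses two published results.

**Shallow-cut theorem** [4, Theorem 4.6.1]. *For a body given as in Section 1, one can compute in oracle-polynomial time a rational point $a$ and a rational matrix $A\succ0$ such that*
$$
a+\frac{A^{1/2}B}{(n+1)\sqrt n}\subset K\subset a+A^{1/2}B .
$$

**Convex minimization** [4, Theorem 4.3.13]. *Let a convex body $\Omega$ be given by a weak membership oracle, an inscribed ball, and a circumscribed ball. Let a convex function $f$ on the ambient space be given by an approximate evaluation oracle. For rational $\xi>0$, one can compute in oracle-polynomial time a rational $Y\in\Omega^{+\xi}$ with $f(Y)\le f(X)+\xi$ for all $X\in\Omega^{-\xi}$.*

**Lemma A.1.** *Let $\Omega$ be the body defined by (3.2) from a rational $\rho$-rounding, and let $f$ be a convex quadratic function with rational coefficients. For rational $\nu>0$, one can compute in oracle-polynomial time a rational $X\in\Omega$ with $f(X)\le\min_\Omega f+\nu$.*

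*Proof.* Let $(a,F)$ be the rounding, and let $\gamma$ be the gauge of the normalized body. The set $\rho FB$ contains a ball of radius $r$, so $\|F^{-1}\|\le\rho/r$. A weak membership query at $a+Fx$ therefore shows either that $\gamma(x)\le1+\xi\rho/r$ or that $\gamma(x)>1-\xi\rho/r$. Since $\|x\|/\rho\le\gamma(x)\le\|x\|$, bisection along the ray through $x$ approximates $\gamma(x)$ to any prescribed accuracy in polynomial time. The same is then true of the gauge $\gamma_\Omega$.

Proposition 3.2 gives rational radii $r'$ and $R'$ of origin-centered balls inside and around $\Omega$. If $\gamma_\Omega(X)\le1+\xi/R'$, then $X\in\Omega^{+\xi}$. If $\gamma_\Omega(X)>1-\xi/R'$ and $\xi<r'$, then $X\notin\Omega^{-\xi}$, as one sees by moving outward along the ray through $X$. Thus $\Omega$ has a weak membership oracle.

Apply convex minimization with $\xi<r'$, and put $X=Y/(1+\xi/r')$. Then $X\in\Omega$. If $X^*$ is a true minimizer, then $(1-\xi/r')X^*\in\Omega^{-\xi}$. Each of these two rescalings moves a point by at most $\xi R'/r'$. Hence
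$$
f(X)\le f(X^*)+\xi\,(1+2\ell R'/r'),
$$
where $\ell$ is a Lipschitz constant for $f$ on the ball of radius $2R'$. A value of $\xi$ with polynomial binary length makes this error at most $\nu$. ∎

**Lemma A.2.** *Let $(a,F)$ be a $\rho$-rounding of a body containing a ball of radius $r$, and let $0<\omega\le1/4$. If*
$$
\|\tilde a-a\|\le\frac{\omega r}{2\rho},\qquad
\|\tilde F-(1-\omega)F\|\le\frac{\omega r}{2\rho},
$$
*then $(\tilde a,\tilde F)$ is a $(1+4\omega)\rho$-rounding. For all $\rho\le\rho_0$, such a pair can be chosen on any grid of mesh at most $\omega r/(2n\rho_0)$.*

*Proof.* Use $\|F^{-1}\|\le\rho/r$ and pass to normalized coordinates. The new center has norm at most $\omega/2$. The new matrix has singular values between $1-3\omega/2$ and $1-\omega/2$. The new ellipsoid is therefore contained in $B$. Its concentric dilate by the factor
$$
\frac{\rho+\omega/2}{1-3\omega/2}\le(1+4\omega)\rho
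$$
contains $\rho B$. The last assertion follows by rounding $a$ and $(1-\omega)F$ entrywise. ∎
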